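\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\CC}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\seeproof}[1]{\begin{proof}See Appendix~\ref{proof:#1}.\end{proof}}

\title{Anomalous localised resonance near shells of arbitrary shape:\\
prescribed cloaking regions and generic intermittency}
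\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study which shapes support cloaking by anomalous localised resonance in two-dimensional quasistatics, for a homogeneous isotropic shell whose permittivity tends to $-1$. Every smooth shell becomes a cloak after an arbitrarily $C^\infty$-small deformation, and the cloaking region can be prescribed. It can be made to contain any compact exterior set with connected complement, while staying in any connected neighbourhood of that set and the structure. Its boundary is sharp for both power blow-up and localisation, and the blow-up exponent is given by a harmonic measure. Other small deformations give a convergent far field for all sources, together with either almost maximal blow-up on a given compact set or exact invisibility of the shell in the zero-loss limit. Cloaking shapes are thus dense. They are also meagre: for a generic smooth shell, every source that interacts with it has intermittent power and a resonance that fills the plane, whatever the detuning.
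\end{abstract}

\section{Introduction}
A coating whose permittivity is opposite to that of its surroundings carries surface modes of arbitrarily short wavelength. At small loss, a nearby source can drive these modes so strongly that the absorbed power diverges, while the resonant field remains confined to a bounded region. A source operating at fixed power then fades from the view of a distant observer. This is cloaking by anomalous localised resonance. It was discovered for concentric circles of radii $r_i<r_e$, where the cloaking region ends at the radius $(r_e^3/r_i)^{1/2}$ \cite{nmm,milton}; see \cite{review} for its history.

We ask which other shapes behave in this way. The core and the exterior have permittivity one, and the shell has the constant scalar permittivity $-1+c\ell^p+i\ell$, where $\ell\downarrow0$ is the loss. Kohn, Lu, Schweizer and Weinstein \cite{kohn} asked whether the dependence on the source position and the localisation of the field are special to radial geometry. Their variational method addresses the first property, mainly for a circular outer interface, and leaves the second open.

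For an arbitrary shell, blow-up is characterised in \cite{ammari} through the spectrum of a Neumann--Poincar\'e operator, but this does not locate a cloaking region. Sharp regions are known for confocal ellipses \cite{chung}, and eccentric circles can be treated by a M\"obius map \cite{yulim}. Nguyen's doubly complementary media \cite{nguyen} allow general geometries by adapting a variable anisotropic coefficient to them. Most recently, Alexopoulos \cite{alex} classified the power for all detuning exponents, and found the sharp localisation boundary, for images of an annulus under $w+\eps w^{-2}$ with $\eps$ small. That work is our starting point. To our knowledge, all homogeneous isotropic shells with a known sharp cloaking region are conformal images of circular or elliptical ones, under maps that remain univalent well beyond the shell.

We show that cloaking occurs arbitrarily close to every smooth shape, and that the cloaking region can be chosen independently of that shape. For example, one can cloak a distant disc and leave almost all of the space between it and the shell uncloaked. Inside the region, the power exponents of \cite{alex} hold with a harmonic measure in place of the conformal source distance. We also find, near every shape, shells whose far field converges for all sources, and shells that are invisible in the limit. The latter contrast with the rigidity of neutral inclusions of positive conductivity \cite{kanglee}. Finally, we prove that a generic smooth shell has no cloaking region at all. The intermittency found in \cite{alex} for strong detuning then occurs for every interacting source, even without detuning. The answer to the question of \cite{kohn} is therefore that the phenomenon is dense among smooth shapes, but meagre.

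The main construction folds the shell conformally onto a perforated part of the dielectric. A row of nearly touching holes lets a thick shell fit onto a thin collar, at the price of a very small corrugation of the interfaces. Cancelling a negative medium against its mirror image is an idea of Pendry and Ramakrishna \cite{pendry}, and comparing a field with its reflection is the technique of \cite{nguyen}. Our mirror is multiply connected, so separation of variables is unavailable. We replace it by a weighted maximum principle and a flux symmetry modelled on Stahl's $S$-property from rational approximation \cite{stahl}. The other constructions combine folded geometries \cite{leonhardt,folded} with Melnikov's observation that rational lemniscates carry exact plasmons \cite{eks}; see also \cite{lpy}.

Section~\ref{sec:main} contains the problem and the results, and Section~\ref{sec:energy} the operator formulation. Section~\ref{sec:mirror} analyses mirror shells, which are constructed in Section~\ref{sec:construction}. Section~\ref{sec:fold} treats convergent far fields and invisibility, and Section~\ref{sec:generic} treats generic shells. The lemmas are proved in the appendices.

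\begin{notation}
We identify $\mathbb R^2$ with $\C$ and denote the Riemann sphere by $\widehat\C$. We write $A\lesssim B$ if $A\le CB$ in the limiting regime, with $C$ depending only on fixed data, and $A\asymp B$ if also $B\lesssim A$. The relation $A=\ell^{\beta+o(1)}$ means $\log A/\log\ell\to\beta$.
\end{notation}

\section{Problem and main results}\label{sec:main}
\subsection{Problem setting}
A \emph{shell} is a set $\Omega_s=\Omega_e\setminus\overline{\Omega_i}$, where $\Omega_i\Subset\Omega_e$ are bounded Jordan domains with $C^\infty$ boundaries $\Gamma_i,\Gamma_e$. It is \emph{analytic} if $\Gamma=\Gamma_i\cup\Gamma_e$ is real-analytic. For $\ell\ge0$ set
\[
 s_\ell=-1+c\ell^p+i\ell,\qquad a_\ell=s_\ell\ \text{ in }\Omega_s,\qquad a_\ell=1\ \text{ elsewhere}.
\]
The material path is \emph{sectorial} if $p\ge1$ and $c\in\mathbb R$, which includes the classical case $c=0$. It is \emph{tangential} if $0<p<1$ and $c\in\mathbb R\setminus\{0\}$.

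A \emph{source} is a real $f\in C_c^\infty(\C\setminus\overline{\Omega_e})$ with mean zero. Its free potential is $F=\frac1{2\pi}\log|\cdot|*f$. For $\ell>0$, the potential $u_\ell$ is the finite-energy solution of
\[
 \nabla\cdot(a_\ell\nabla u_\ell)=f\quad\text{in }\C,\qquad u_\ell(z)\to0\quad\text{as }z\to\infty .
\]
The dissipated power and the scattered energy in a set $X$ are
\[
 E(\ell)=\ell\int_{\Omega_s}|\nabla u_\ell|^2\qquad\text{and}\qquad S_X(\ell)=\int_X|\nabla(u_\ell-F)|^2 .
\]
Following \cite{ammari}, a source is cloaked if $E\to+\infty$ and $u_\ell/\sqrt E\to0$ outside some disc.

\subsection{Shapes, sources and target regions}
We give the set of shells the $C^\infty$ topology, in which neighbouring shells are described by small normal graphs over $\Gamma$. This space is locally homeomorphic to a Fr\'echet space, hence is a Baire space. Analytic shells are dense in it.

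A source is \emph{active} if $F$ is not constant in $\Omega_e$. Otherwise $u_\ell=F$ and $E=0$. A \emph{dipole centred at $z_0$} is a source $\mathbf e\cdot\nabla\chi_0(\cdot-z_0)$, where $\mathbf e$ is a unit vector and $\chi_0$ is a radial bump of integral one, supported in a disc of radius less than $\operatorname{dist}(z_0,\Omega_e)$. Changing $\chi_0$ adds the same element of $C_c^\infty(\C\setminus\overline{\Omega_e})$ to $F$ and to $u_\ell$. It affects neither $E$ nor $S_X$, so we may take the support as small as we wish.

A pair $(K,N)$ is \emph{admissible} for a shell if $K\subset\C\setminus\overline{\Omega_e}$ is a compact set, possibly empty, with connected complement, and $N$ is a connected open set containing $K\cup\overline{\Omega_e}$.

\subsection{Main results}
In each statement the shell is chosen once and does not depend on the loss, the path or the source.

\begin{theorem}[Cloaking of a prescribed region]\label{mainregion}
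Let $(K,N)$ be admissible for a shell. Every neighbourhood of this shell contains an analytic shell $\Omega_s$ with the following properties. There is a bounded domain $\CC\subset\C\setminus\overline{\Omega_e}$, whose boundary consists of $\Gamma_e$ and finitely many other disjoint analytic Jordan curves, such that
\[
 K\subset\CC\subset N ,
\]
and $\C\setminus N$ lies in the unbounded component of $\OO=\C\setminus\overline{\Omega_e\cup\CC}$. Let $\alpha$ be harmonic in $\CC$, equal to $0$ on $\Gamma_e$ and to $1$ on the rest of $\partial\CC$.
\begin{enumerate}
\item On sectorial paths, every dipole centred at $z_0\in\CC$ has $E(\ell)=\ell^{\alpha(z_0)-1+o(1)}\to+\infty$. Every dipole centred in $\OO$, and every source supported in one component of $\OO$, has $E(\ell)\to0$.
\item On sectorial paths, every dipole centred in $\CC$ satisfies
\[
 \frac{S_X(\ell)}{E(\ell)}\to0\quad\text{for every closed }X\subset\OO,\qquad
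 \frac{S_X(\ell)}{E(\ell)}\to+\infty\quad\text{for every disc }X\subset\CC .
\]
\item On tangential paths, every dipole centred at $z_0\in\CC$ satisfies
\[
 \liminf_{\ell\downarrow0}\frac{\log E(\ell)}{\log(1/\ell)}=p\,(2-\alpha(z_0))-1,\qquad
 \limsup_{\ell\downarrow0}\frac{\log E(\ell)}{\log(1/\ell)}\le1-p\,\alpha(z_0),
\]
with equality in the second relation for at least one sign of $c$.
\end{enumerate}
\end{theorem}

Thus $\CC$ is exactly the cloaking region, up to its boundary. The next theorem gives cloaking in the stronger form of \cite{ammari}, where the unnormalised far field stays bounded.

\begin{theorem}[Convergent far field and invisibility]\label{mainfold}
Fix a shell, any compact set $K\subset\C\setminus\overline{\Omega_e}$ and $0<\eps<1$. Every neighbourhood of the shell contains analytic shells $\Omega_s^1$ and $\Omega_s^2$ for which the following holds on sectorial paths. There is $R>0$ such that $u_\ell$ converges uniformly on $\{|z|\ge R\}$ for every source, and $E(\ell)\lesssim\ell$ for sources supported there. Moreover:
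\begin{enumerate}
\item For $\Omega_s^1$, every dipole centred in $K$ has $E(\ell)\gtrsim\ell^{-1+\eps}$.
\item For $\Omega_s^2$, the limit on $\{|z|\ge R\}$ is the free potential $F$, for every source. Every dipole centred close enough to the outer interface has $E(\ell)\to+\infty$.
\end{enumerate}
\end{theorem}

One always has $E\lesssim\ell^{-1}$ and $\|\nabla u_\ell\|_{L^2}\lesssim\ell^{-1}$. A generic shell comes close to both bounds infinitely often.

\begin{theorem}[Generic intermittency]\label{maingeneric}
Every shell outside a meagre set has the following properties.
\begin{enumerate}
\item For every active source and every sectorial or tangential path, $\liminf_{\ell\downarrow0}E(\ell)=0$, and there is a sequence $\ell_m\to0$ such that
\[
 E(\ell_m)=\ell_m^{-1+o(1)}\qquad\text{and}\qquad\|\nabla u_{\ell_m}\|_{L^2(B)}=\ell_m^{-1+o(1)}\quad\text{for every disc }B\subset\C .
\]
In particular, no source is cloaked, and no active source has a bounded far field.
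\item For every admissible $(K,N)$ and every sectorial path, there is a sequence of losses tending to zero along which $E\to+\infty$ and $S_{\C\setminus N}/E\to0$ for all dipoles centred in $K$, while $E\to0$ for all sources supported outside $N$.
\end{enumerate}
\end{theorem}

\begin{remark}[Freedom of the cloaking region]
Take for $K$ a finite union of disjoint closed squares, and for $N$ a thin neighbourhood of $K$, of $\overline{\Omega_e}$ and of some connecting arcs. Theorem~\ref{mainregion} then shows that any bounded measurable exterior set is a cloaking region up to an arbitrarily small area. The choice $K=\emptyset$ shows that an arbitrarily small smooth deformation of the concentric shell can collapse its classical cloaking region to an arbitrarily thin collar.
\end{remark}

\begin{remark}[Scope]
The results concern prescribed sources in the quasistatic zero-loss limit. The exponent $1-\alpha$ may be very small on $K$, and we do not estimate the loss at which the asymptotic regime begins. The threshold cases, which \cite{alex} resolves for its family, are not treated. Invisibility of the shell itself is claimed only for $\Omega_s^2$.
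\end{remark}

\section{Energy-space formulation}\label{sec:energy}
To compare different shapes, we use Poincar\'e's variational operator \cite{kps} on a space that does not depend on the shell. Let $\HH$ be the space of $v\in H^1_{\rm loc}(\C)$ with $\nabla v\in L^2$, modulo constants, and define
\[
 (v,w)=\int_\C\nabla v\cdot\nabla\overline w\qquad\text{and}\qquad (Jv,w)=-\int_\C a_0\nabla v\cdot\nabla\overline w .
\]
Then $J$ is self-adjoint, $\|J\|\le1$, and $(F,v)=-\int f\overline v$. By dominated convergence, $J$ depends continuously on the shell in the strong operator topology.

Let $\Pi_t$ be the spectral projection of $J$ on $[-t,t]$, and let $\mu$ be the spectral measure of $F$. Test functions supported in one component of $\C\setminus\Gamma$ are eigenvectors with eigenvalue $\pm1$. Hence the elements of $\operatorname{Ran}\Pi_t$ are harmonic off $\Gamma$ when $t<1$.

As in \cite{alex}, we use the coordinate $\zeta=x+iy=(1+s_\ell)/(1-s_\ell)$. It satisfies $y\asymp\ell$ and $|\zeta|\asymp\ell^{\min(p,1)}$, and $x\sim c\ell^p/2$ on tangential paths. For any $\zeta$ with $y>0$ put
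\[
 \EE(\zeta)=y\int\frac{1+\lambda}{|\zeta-\lambda|^2}\,d\mu(\lambda).
\]

\begin{lemma}[Resolvent representation]\label{resolvent}
We have
\begin{equation}\label{rep}
 u_\ell=(1+\zeta)(\zeta-J)^{-1}F=F+(I+J)(\zeta-J)^{-1}F,\qquad E(\ell)=\EE(\zeta)=\Im\int f\,(u_\ell-F).
\end{equation}
For $|\zeta|\le1/4$,
\begin{gather}
 \tfrac12\EE(\zeta)\le y\|(\zeta-J)^{-1}F\|^2\le2\EE(\zeta)+16y\|F\|^2,\label{norm}\\
 \frac y{|\zeta|}\,\EE(i|\zeta|)\lesssim\EE(\zeta)\lesssim\frac{|\zeta|}y\,\EE(i|\zeta|).\label{harnack}
\end{gather}
\end{lemma}
\seeproof{resolvent}

\begin{lemma}[Spectrum near the origin]\label{spectrum}
Fix $\eps>0$. The spectrum of $J$ has $O(t^{-\eps})$ points outside $[-t,t]$. On a tangential path, for every small $t$ there is $\ell\asymp t^{1/p}$ with
\begin{equation}\label{gap}
 E(\ell)\lesssim\ell\,t^{-1-\eps}\,\EE(it).
\end{equation}
An element of $\ker J$ that is constant on a disc is zero in $\HH$.
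\end{lemma}
\seeproof{spectrum}

\section{Mirror shells}\label{sec:mirror}
We now isolate the geometric structure that produces a sharp cloaking region. A part of the dielectric is reflected into the shell, and the edges of its image meet in pairs with equal flux.

\begin{definition}[Mirror shell]\label{defmirror}
Consider an analytic shell and finitely many analytic Jordan domains $U_j\subset\widehat\C$, called holes. Suppose that their closures are disjoint from one another and from $\overline{\Omega_s}$, that one hole contains $\infty$, and that at least one lies in the core. Put
\[
 \Lambda=\bigcup_j\partial U_j,\qquad \MM=\C\setminus\Big(\overline{\Omega_s}\cup\bigcup_j\overline{U_j}\Big),\qquad \CC=\MM\setminus\Omega_e .
\]
Let $\alpha$ be harmonic in $\MM$, with $\alpha=0$ on $\Gamma$ and $\alpha=1$ on $\Lambda$. The shell is a mirror shell if:
\begin{enumerate}
\item There is a map $\sigma$, antiholomorphic near $\overline\MM$, injective on $\MM$ and equal to the identity on $\Gamma$, with $\sigma(\MM\cup\Lambda)\subset\Omega_s$.
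\item There is a smooth involution $\iota$ of $\Lambda$ that reverses the orientation induced by $\MM$, preserves the measure $|\nabla\alpha|\,ds$, and satisfies $\sigma\circ\iota=\sigma$.
\end{enumerate}
\end{definition}

For the annulus $\rho<|z|<1$, take $\sigma=1/\overline z$ on $1<|z|<\rho^{-1/2}$ and $\sigma=\rho^2/\overline z$ on $\rho^{3/2}<|z|<\rho$. Then $\CC$ is the classical cloaking region and $\alpha=2\log|z|/\log(1/\rho)$.

The following estimate is the analytic core of the paper. It shows that $\alpha$ governs the decay of all nearly resonant fields, and that there is a strict gain beyond the exponent $1/2$ in the holes.

\begin{lemma}[Decay of nearly resonant fields]\label{decay}
Consider a mirror shell and fix $\eps>0$. Uniformly for $0<t\le1/2$ and unit vectors $v\in\operatorname{Ran}\Pi_t$,
\begin{align}
 |\nabla v|&\lesssim t^{\alpha/2-\eps}&&\text{on each compact subset of }\MM,\label{decayin}\\
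 |\nabla(v\circ\sigma-v)|&\lesssim t^{1/2-\eps}&&\text{on }\MM.\label{decayodd}
\end{align}
For each compact $X\subset\bigcup_jU_j$ there is $\delta>0$ such that
\begin{equation}\label{decayout}
 \|\nabla v\|_{L^2(X)}\lesssim t^{1/2+\delta}.
\end{equation}
\end{lemma}
\seeproof{decay}

By duality, these bounds limit the coupling of a source to small eigenvalues. For dipoles in $\CC$, the bound is attained at every scale.

\begin{lemma}[Spectral weight of a source]\label{weight}
For a mirror shell and a dipole centred at $z_0\in\CC$,
\[
 \|\Pi_tF\|=t^{\alpha(z_0)/2+o(1)}\qquad(t\downarrow0),
\]
uniformly in the direction and locally uniformly in $z_0$. For each compact $X\subset U_j\cap\C$ there is $\delta>0$ such that $\|\Pi_tF\|\lesssim t^{1/2+\delta}\|f\|_{L^2}$ for all mean-zero $f\in L^2$ supported in $X$.
\end{lemma}
\seeproof{weight}

\section{Corrugation and proof of the prescribed-region theorem}\label{sec:construction}
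It remains to find mirror shells near a given shape. Write $Z(a,b)=\{w\in\C/2\pi\mathbb Z:a<\Im w<b\}$. The ordinary mirror of the shell $Z(-h,h)$ needs a collar of height $h$ on each side, which a general shape does not provide. Perforation removes this restriction.

\begin{lemma}[Mirrors in a thin collar]\label{corrugation}
Let $0<d<h$ and $T>h+d$. Let $\Phi:Z(-T,T)\to\C$ be injective and holomorphic, with the upper end facing infinity. There is a sequence of mirror shells converging to $\Phi(Z(-h,h))$ in $C^\infty$ such that $\overline\MM\subset\Phi(Z(-T,T))$, and each compact subset of $\Phi(Z(h+d/2,h+d))$ eventually lies in $\CC$.
\end{lemma}
\seeproof{corrugation}

A collar that is conformally thin can still reach distant sets through narrow necks.

\begin{lemma}[A collar reaching the target]\label{collar}
Let $(K,N)$ be admissible for an analytic shell. There are $h,d,T,\Phi$ as in Lemma~\ref{corrugation} such that $\Phi(Z(-h,h))$ lies in any given neighbourhood of the shell, $K\subset\Phi(Z(h+d/2,h+d))$, and the image of $\Phi$ lies in a simply connected subdomain of $N$.
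\end{lemma}
\seeproof{collar}

\begin{proof}[Proof of Theorem~\ref{mainregion}]
Approximate the shell by an analytic one, and apply Lemmas~\ref{collar} and~\ref{corrugation}. This gives a mirror shell with $K\subset\CC$. The outer boundary of $\CC$ lies in a simply connected subdomain of $N$, hence so does its interior. The components of $\OO$ are the exterior holes, with $\infty$ removed.

Let $\zeta\to0$ in a sector $y\gtrsim|\zeta|$, and put $t_j=2^j|\zeta|$. Set $P_0=\Pi_{t_0}$ and $P_j=\Pi_{t_j}-\Pi_{t_{j-1}}$ as long as $t_j\le1/2$. On the spectral support of $P_j$ we have $|\zeta-\lambda|\asymp t_j$, so
\[
 y\,t_0^{-2}\|P_0F\|^2\lesssim\EE(\zeta)\lesssim y\|F\|^2+y\sum_jt_j^{-2}\|P_jF\|^2 .
\]
By Lemma~\ref{weight}, $\EE(\zeta)\to0$ for a source in a hole, while a dipole centred at $z_0\in\CC$ has
\begin{equation}\label{sector}
 \EE(\zeta)=|\zeta|^{\alpha_0-1+o(1)},\qquad\alpha_0=\alpha(z_0)\in(0,1).
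\end{equation}
This proves the first assertion.

For such a dipole, \eqref{rep} gives $\|P_j(u_\ell-F)\|\lesssim t_j^{\alpha_0/2-1-\eps}$. The remaining spectral part of $u_\ell-F$ is bounded in $\HH$ and harmonic in the exterior. Let $X\subset\OO$ be closed, and apply \eqref{decayout} to its closure in $\widehat\C$. We may assume $\delta<(1-\alpha_0)/2$, and we take $\eps=\delta/2$. Summation gives
\[
 S_X^{1/2}\lesssim|\zeta|^{(\alpha_0-1+\delta)/2}=o(E^{1/2}).
\]
In the same way, \eqref{decayin} gives $|\nabla(u_\ell-F)|\lesssim\ell^{(\alpha_0+\alpha)/2-1-2\eps}$ locally uniformly in $\CC$, for every $\eps>0$. The subharmonic functions
\[
 \varphi_\ell=\frac{\log|\nabla(u_\ell-F)|}{\log(1/\ell)}-1+\frac{\alpha_0+\alpha}2
\]
are therefore at most $o(1)$ on compact subsets of $\CC$. The last identity in \eqref{rep} gives $|\nabla(u_\ell-F)(z_0)|\ge E$, so $\varphi_\ell(z_0)\to0$.

Recall that a sequence of subharmonic functions on a domain, locally bounded above and not tending locally uniformly to $-\infty$, has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic function that dominates its pointwise upper limit \cite[Theorem 4.1.9]{hormander}. Here every such limit is nonpositive and vanishes at $z_0$, so it is zero. Thus $\varphi_\ell\to0$ in $L^1_{\rm loc}(\CC)$. For a disc $X\Subset\CC$ centred at $z_1$, Jensen's inequality now gives $S_X/E\ge\ell^{\alpha(z_1)-1+o(1)}$. This proves the second assertion.

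On a tangential path, \eqref{harnack} and \eqref{sector} give
\[
 \ell^{1-p(2-\alpha_0)+o(1)}\le E(\ell)\le\ell^{p\alpha_0-1+o(1)} .
\]
The left exponent is attained along a sequence by \eqref{gap}. For the right one, the set $\{t^2<|\lambda|\le t\}$ has $\mu$-mass $t^{\alpha_0+o(1)}$ and contains $t^{-o(1)}$ spectral points. Hence there are nonzero eigenvalues $\lambda\to0$, all of one sign, with $\mu(\{\lambda\})\ge|\lambda|^{\alpha_0+o(1)}$. If $c$ has that sign, choose small $\ell$ with $x=\lambda$. Then $E\gtrsim\mu(\{\lambda\})/y\ge\ell^{p\alpha_0-1+o(1)}$.
\end{proof}

\begin{remark}[Uniformity]\label{uniform}
Formula \eqref{rep} defines the field for every $\zeta$ with $y>0$. The proof shows that the limits $\EE\to+\infty$, $S_X/\EE\to0$ and $\EE\to0$ are uniform for $\zeta$ in a fixed sector, for dipoles centred in $K$, and for $L^2$-bounded sets of mean-zero $f$ supported in a fixed compact subset of $\C\setminus N$.
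\end{remark}

\section{Folds and proof of far-field convergence}\label{sec:fold}
To control the unnormalised far field of all sources, we need a global reflection. Call a map \emph{folded} if it is locally Lipschitz, holomorphic off $\overline{\Omega_s}$ and antiholomorphic in $\Omega_s$. If $\FF$ is folded and $H$ is harmonic near its range, then
\begin{equation}\label{foldsolves}
 \nabla\cdot\big(a_0\nabla(H\circ\FF)\big)=0 .
\end{equation}
Indeed, $a_0\nabla(H\circ\FF)$ is locally the rotated gradient of the Lipschitz function $H^*\circ\FF$, where $H^*$ is a harmonic conjugate. A \emph{fold} is a folded map $\FF:\C\to\C$ with a simple pole at infinity.

\begin{lemma}[Far field of a shell with a fold]\label{farfield}
Suppose that a shell has a fold $\FF$. There is $R>0$ such that, on sectorial paths and for every source,
\[
 u_\ell(\xi)\to\frac1{2\pi}\int\log|\FF(\xi)-\FF(\cdot)|\,f\qquad\text{uniformly for }|\xi|\ge R .
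\]
If the source is supported in $\{|z|\ge R\}$, then $E(\ell)\lesssim\ell$.
\end{lemma}
\seeproof{farfield}

We obtain folds from lemniscates, since $1/\overline G=G$ wherever $|G|=1$. The next lemma is a simultaneous form of Runge's theorem and Hilbert's lemniscate theorem; see \cite{walsh} for the classical statements.

\begin{lemma}[Lemniscate approximation]\label{lemniscate}
Let $D$ be a bounded domain whose boundary consists of finitely many disjoint analytic Jordan curves. Let $H$ be a rational function with all its poles in $D$, and let $X\subset\widehat\C\setminus\overline D$ be compact. There are rational $H_n$ and $M_n>0$ such that $H_n(\infty)=H(\infty)$, $H_n\to H$ uniformly on $X$, and $\{|H_n|>M_n\}\to D$ in $C^\infty$, with $H_n'\ne0$ on $\{|H_n|=M_n\}$.
\end{lemma}
\seeproof{lemniscate}

Blow-up will follow from cut-off plasmons, in the spirit of \cite[Proposition 3.3]{kohn}.

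\begin{lemma}[Trial functions]\label{trial}
Let $0<b,\beta<1$. Suppose that $v_k\in\HH$, $k\ge1$, satisfy $\|v_k\|\lesssim k$, $\|Jv_k\|\lesssim kb^k$ and $|(F,v_k)|\gtrsim kb^{\beta k}$. Then $E(\ell)\gtrsim\ell^{2\beta-1}$ on sectorial paths.
\end{lemma}
\seeproof{trial}

\begin{proof}[Proof of Theorem~\ref{mainfold}]
We may assume that the given shell is analytic.

\emph{Construction of $\Omega_s^1$.} Apply Lemma~\ref{lemniscate} with $D=\Omega_s$, with $H=1/(z-a)$ for some $a\in\Omega_s$, and with $X$ a compact neighbourhood of $K$. Fix $n$ large and put $G=H_n/M_n$. Then $\{|G|>1\}$ is a nearby shell, $G(\infty)=0$, and neither $G$ nor $G'$ vanishes on $K$.

Let $G_q=G+qz$ with $q>0$ small. Since $|G|\le1/4$ outside a fixed disc, the set
\[
 \Omega_s^1=\{|z|\le1/(2q):|G_q(z)|>1\}
\]
is an analytic shell that converges to $\{|G|>1\}$ as $q\to0$. It contains all finite poles of $G_q$. Hence the map $\FF$ equal to $1/\overline{G_q}$ in $\Omega_s^1$ and to $G_q$ elsewhere is a fold, and Lemma~\ref{farfield} applies.

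We have $|\FF|\le1$ for $|z|\le1/(2q)$. There are also $c_0\in(0,1)$ and $C_0$, independent of small $q$, such that
\[
 |\FF|,|\FF'|\ge c_0\quad\text{on }K,\qquad |\FF|\le b:=C_0\sqrt q\quad\text{for }1\le\sqrt q\,|z|\le2 .
\]
Fix $q$ with $b^{\eps/2}\le c_0$. Set $v_k=\chi(\sqrt q\,z)\FF^k$, where $\chi$ is a smooth cut-off equal to one for $|z|\le1$ and to zero for $|z|\ge2$. Then $\|v_k\|\lesssim k$. By \eqref{foldsolves}, $\nabla\cdot(a_0\nabla v_k)$ is supported in the cut-off annulus and is $O(kb^k)$, so $\|Jv_k\|\lesssim kb^k$. For a dipole centred at $z_0\in K$, we have $|(F,v_k)|=|v_k'(z_0)|\ge kc_0^k$. Lemma~\ref{trial} with $\beta=\eps/2$ gives the claimed bound.

\emph{Construction of $\Omega_s^2$.} Let $\mathbb D$ be the unit disc. After truncating the Taylor series of a Riemann map, we may assume that $\Omega_e=\psi(\mathbb D)$, where $\psi$ is a polynomial, injective near $\overline{\mathbb D}$, with $\psi(0)\in\Omega_i$. Apply Lemma~\ref{lemniscate} with
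\[
 D=\mathbb D\cap\psi^{-1}(\Omega_i),\qquad H(w)=\overline{\psi(1/\overline w)},\qquad X=\{|w|\ge r\}\cup\{\infty\},
\]
where $r<1$ is close to one. The functions $\psi_n(w)=\overline{H_n(1/\overline w)}$ converge to $\psi$ on $|w|\le1/r$, so they are eventually injective near $\overline{\mathbb D}$. Let $\Omega_s^2$ have outer domain $\psi_n(\mathbb D)$ and core $\psi_n(\{|H_n|>M_n\})$. It converges to the given shell as $n\to\infty$. Define
\[
 \FF(z)=z\ \text{ in the exterior},\qquad
 \FF(\psi_n(w))=\begin{cases}\overline{H_n(w)}&\text{in the shell},\\ M_n^2/H_n(w)&\text{in the core}.\end{cases}
\]
These expressions agree on both interfaces, so $\FF$ is a fold. It is the identity in the exterior, and hence the limit in Lemma~\ref{farfield} is $F$.

Finally, choose $b<1$ such that $\psi_n$ is injective near the annulus $b\le|w|\le1/b$ and maps it away from the closed core. In the coordinate $w$, take $w^{-k}$ for $|w|\ge1$ and $\overline w^{\,k}$ for $|w|\le1$, and cut off this folded function just outside the annulus. The resulting $v_k$ satisfy $\|v_k\|\lesssim k$ and $\|Jv_k\|\lesssim kb^k$. For a dipole centred at $\psi_n(w_0)$ with $1<|w_0|<b^{-1/2}$, we have $|(F,v_k)|\gtrsim k|w_0|^{-k}$. Lemma~\ref{trial} applies with $\beta<1/2$.
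\end{proof}

\section{Proof of generic intermittency}\label{sec:generic}
At a fixed positive loss the field depends continuously on the shell. A generic shell therefore imitates, at suitable losses, every dense family of shells. Mirror shells supply the vanishing responses, and the following family supplies the peaks.

Fix an open set $N$, a point $a\in N$, integers $k,r\ge1$ and $b\in\C\setminus\{0\}$. Let $\mathscr S$ be the set of real mean-zero $f\in L^2$, supported in $\{|z|\le r\}\setminus N$, such that
\[
 \|f\|_{L^2}\le r\qquad\text{and}\qquad\Big|\int f\,(z-a)^{-k}-b\Big|\le|b|/2 .
\]
By Rellich's theorem, the corresponding potentials $F$ form a compact subset of $\HH$.

\begin{lemma}[Uniformly resonant shells]\label{resonant}
Suppose that $a\in\Omega_s$ and $\overline{\Omega_e}\subset N$. Every neighbourhood of $\Omega_s$ contains shells $\Omega^q$, $0<q<q_0$, whose operators $J_q$ have the following property. For each disc $B$,
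\[
 \|\nabla(\zeta-J_q)^{-1}F\|_{L^2(B)}\gtrsim1/y,
\]
uniformly for small $q$, for $f\in\mathscr S$, and for $|\zeta|=q^k$ with $y>0$.
\end{lemma}
\seeproof{resonant}

\begin{proof}[Proof of Theorem~\ref{maingeneric}]
The vector $(\zeta-J)^{-1}F$ is jointly continuous in the shell, in $F$, and in $\zeta$ with $y>0$. Strict inequalities for it that hold over compact sets of $(\zeta,F)$ thus define open sets of shells.

Let $K$ range over finite unions of disjoint closed polygonal Jordan domains with rational vertices, and $N$ over connected finite unions of rational discs. For $m\ge1$, consider the shells for which $(K,N)$ is admissible and there is $t<1/m$ such that, whenever $|\zeta|=t$ and $y\ge t/m$:
\begin{itemize}
\item $\EE>m$ and $S_{\C\setminus N}<\EE/m$ for all dipoles centred in $K$;
\item $\EE<1/m$ for all real mean-zero $f$ supported in $\{|z|\le m\}\setminus N$ with $\|f\|_{L^2}\le m$.
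\end{itemize}
This set is open. By Theorem~\ref{mainregion} and Remark~\ref{uniform}, it is dense in the open set of shells for which $(K,N)$ is admissible.

Next, let $a$ and $b$ have rational coordinates, and enumerate the rational discs as $B_1,B_2,\dots$. For each $(N,a,k,r,b,m)$, consider the shells with $a\in\Omega_s$ and $\overline{\Omega_e}\subset N$ for which there is $t<1/m$ such that
\begin{equation}\label{peak}
 \|\nabla(\zeta-J)^{-1}F\|_{L^2(B_j)}>y^{-1+1/m}\qquad(j\le m,\quad f\in\mathscr S,\quad|\zeta|=t,\quad y\ge t^m).
\end{equation}
This set is open. By Lemma~\ref{resonant}, it is dense among shells with $a\in\Omega_s$ and $\overline{\Omega_e}\subset N$.

The relative complements of these countably many sets are nowhere dense. Fix a shell outside their union. For any admissible $(K,N)$, our countable family contains an admissible pair $(K',N')$ with $K\subset K'$ and $N'\subset N$. A sectorial path crosses every small circle $|\zeta|=t$, and satisfies $y\ge|\zeta|/m$ for large $m$. This proves the second assertion.

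Now fix an active source. Take $K=\emptyset$ and $N$ disjoint from its support. We obtain $t_m\to0$ with $\EE(it_m)\to0$. Then $\liminf E=0$ follows from \eqref{harnack} on sectorial paths, and from \eqref{gap} with $\eps<1/p-1$ on tangential paths.

Choose a rational $a\in\Omega_s$. Since $F$ is not constant near $a$, some moment $\int f\,(z-a)^{-k}$ with $k\ge1$ is nonzero. Thus $f\in\mathscr S$ for suitable $r,b$. Choose $\ell_m\to0$ at which $|\zeta|$ equals the value of $t$ in \eqref{peak}. Since $y\asymp|\zeta|^{1/\min(p,1)}$, the condition $y\ge t^m$ holds for large $m$. Now \eqref{peak}, the bound $\|(\zeta-J)^{-1}\|\le1/y$ and \eqref{norm} give the remaining statements.
\end{proof}

\appendix
\section{Proofs of Section~\ref{sec:energy}}
\subsection{Proof of Lemma~\ref{resolvent}}\label{proof:resolvent}
\begin{proof}
Since $a_\ell=(\zeta+a_0)/(1+\zeta)$, the weak equation reads $(\zeta-J)u_\ell=(1+\zeta)F$. Also $E=\frac\ell2((I+J)u_\ell,u_\ell)$ and $\ell|1+\zeta|^2=2y$, so $E=\EE(\zeta)$. The imaginary part of $\int a_\ell|\nabla u_\ell|^2=-\int f\overline{u_\ell}$ gives the last identity in \eqref{rep}, because $F$ is real.

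For \eqref{norm}, use $1+\lambda\le2$ throughout, $1+\lambda\ge1/2$ for $\lambda\ge-1/2$, and $|\zeta-\lambda|\ge1/4$ for $\lambda<-1/2$. Finally, \eqref{harnack} follows from
\[
 |\zeta-\lambda|\le|\zeta|+|\lambda|\le2|\zeta|+|\zeta-\lambda|\le3|\zeta|\,y^{-1}|\zeta-\lambda| .\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{spectrum}}\label{proof:spectrum}
\begin{proof}
The elements of $\HH$ that are harmonic off $\Gamma$ are the single-layer potentials $\mathcal S\varphi$ with $\varphi\in H^{-1/2}(\Gamma)$ of total charge zero. On their orthogonal complement, $J^2=I$. The jump relations give $J\mathcal S\varphi=-2\mathcal S\mathcal K^*\varphi$, where $\mathcal K^*$ is the Neumann--Poincar\'e operator of $\partial\Omega_s$; see \cite{kps,ammari}. On smooth planar curves its kernel is $C^\infty$, so its eigenvalues decay faster than any power. This gives the count.

For small $t$, we can consequently choose $\ell$ with $t\le|x|\le2t$ and with $x$ at distance at least $t^{1+\eps/2}$ from the spectrum. Then $|\zeta-\lambda|^2\gtrsim t^\eps(t^2+\lambda^2)$ on the spectrum, which proves \eqref{gap}.

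If $Jv=0$, then $v$ is harmonic off $\Gamma$, with equal traces and opposite normal derivatives on the two sides. If it is constant on a disc, it is constant on one component of $\C\setminus\Gamma$. Both normal derivatives then vanish on the boundary of that component. Hence $v$ is harmonic across it and constant on the adjacent components. Repeating the argument covers the plane.
\end{proof}

\section{Proofs of Section~\ref{sec:mirror}}
Let $\varphi$ be smooth on $\overline\MM$ and zero near $\Lambda$. Its \emph{even extension} $\widetilde\varphi$ equals $\varphi$ on $\MM\cup\Gamma$, equals $\varphi\circ\sigma^{-1}$ on $\sigma(\MM)$, and is zero elsewhere. It is Lipschitz, with compact support in the open set $\MM\cup\Gamma\cup\sigma(\MM)$. Conformal invariance of the Dirichlet integral gives, for $v\in\HH$,
\begin{equation}\label{even}
 \|\widetilde\varphi\|^2=2\int_\MM|\nabla\varphi|^2\qquad\text{and}\qquad
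 (Jv,\widetilde\varphi)=\int_\MM\nabla(v\circ\sigma-v)\cdot\nabla\overline\varphi .
\end{equation}
The function $v\circ\sigma-v$ has zero trace on $\Gamma$, and its Dirichlet integral over $\MM$ is at most $2\|v\|^2$.

\subsection{Proof of Lemma~\ref{decay}}\label{proof:decay}
\begin{proof}
Since $J$ commutes with complex conjugation, we may assume that $v$ is real. We may also take $\eps$ small. Put $\omega=1-\alpha$ and $L=\frac12\log(1/t)$, and consider the holomorphic one-forms
\[
 A=\partial(v\circ\sigma),\qquad B=\partial v,\qquad D=A-B .
\]
They are defined on a fixed neighbourhood of $\MM\cup\Lambda$. The form $B$ is also holomorphic in all holes, including at $\infty$. The modulus of a form means that of its coefficient of $dz$.

\emph{Step 1: the mismatch on $\Gamma$.} Let $w=v\circ\sigma-v$. By \eqref{even} and $\|Jv\|\le t$, its normal derivative is $O(t)$ in $H^{-1/2}(\Gamma)$. By Schwarz reflection, $w$ extends harmonically to a fixed neighbourhood of $\Gamma$, with bounded energy. Its normal derivative is therefore bounded in every Sobolev norm on $\Gamma$. Interpolation gives
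\begin{equation}\label{mismatch}
 |D|\lesssim t^{1-\eps/2}=e^{-(2-\eps)L}\qquad\text{on }\Gamma .
\end{equation}
The same reflection and interior estimates prove the lemma when $t$ is bounded away from zero. From now on, $t$ is small.

\emph{Step 2: weighted maximum principle.} Define
\[
 m=\max\Big\{\sup_\Lambda\,(|A|+|D|),\ e^{-(1-2\eps)L}\Big\}.
\]
We will show that the second entry is the larger one. First,
\begin{equation}\label{maxp}
 |A|\lesssim m\,e^{(1-\eps)L\omega}\quad\text{for }0\le\omega\le1-\eps,\qquad
 |D|\lesssim m\,e^{-(1+\eps)L\omega}\quad\text{for }0\le\omega\le1 .
\end{equation}
Indeed, both bounds hold on $\Lambda$, where $\omega=0$. The first holds on $\{\omega=1-\eps\}$, since $|A|\lesssim1$ there and $(1-\eps)^2\ge1-2\eps$. The second holds on $\Gamma$ by \eqref{mismatch}. Since $\log|A|$ and $\log|D|$ are subharmonic and $\omega$ is harmonic, \eqref{maxp} follows.

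\emph{Step 3: a gain in the holes.} Continue $\omega$ across $\Lambda$ by reflection, so that it is negative on the side of the holes. Let $2\pi b_j>0$ be its flux through $\partial U_j$. By Hopf's lemma, $\xi=\exp((\omega+i\omega^*)/b_j)$ is a conformal coordinate near $\partial U_j$, where $\omega^*$ is a harmonic conjugate. Fix $\kappa>0$ so small that these coordinates and the three forms are defined on the disjoint collars $|\omega|\le3\kappa$.

The involution $\iota$ preserves flux and reverses orientation. Hence paired curves have the same $b_j$, and in these coordinates $\iota$ is $\xi\mapsto e^{i\theta_j}/\xi$. This formula extends $\iota$ holomorphically to the collars, where
\[
 \omega\circ\iota=-\omega,\qquad\sigma\circ\iota=\sigma,\qquad\iota^*A=A .
\]
Glue the holes, enlarged by their collars, by means of $\iota$. Each component of the quotient is a Riemann sphere. It consists either of two discs glued to each other, or of one disc whose boundary is folded onto an arc. In the latter case $\xi+e^{i\theta_j}/\xi$ is a coordinate near the arc.

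Fix a component, and let $\Lambda'$ be the boundary of the one or two holes that form it. Let $Y$ be a uniformising coordinate with its pole outside the collars. For $z$ in one of these holes with $\omega(z)=-2\kappa$, put $g=1/(Y-Y(z))$. This function is $\iota$-invariant, and its only pole in these holes is at $z$. It is bounded on $|\omega|\le\kappa$, uniformly in $z$. The form $gA$ is $\iota$-invariant and $\iota$ reverses orientation, so $\int_{\Lambda'}gA=0$. The residue theorem gives
\[
 2\pi i\,\frac B{dY}(z)=\int_{\Lambda'}gB=-\int_{\Lambda'}gD .
\]
Move the last contour to $\omega=\kappa$ and use \eqref{maxp}. We obtain
\begin{equation}\label{gain}
 |B|\lesssim m\,e^{-\kappa L}\qquad\text{on }\{\omega=-2\kappa\}.
\end{equation}

\emph{Step 4: separation of frequencies.} On the collar of $\partial U_j$, let $A_\nu,B_\nu,D_\nu$ be the Laurent coefficients of the three forms with respect to $\xi^n\,d\xi/\xi$. We index them by $\nu=n/b_j$, so that $|\xi^n|=e^{\nu\omega}$. Since $\iota^*A=A$, the modulus of $A_{-\nu}$ on a curve equals that of $A_\nu$ on its partner. Cauchy's estimates on $\omega=\kappa$ and $\omega=-2\kappa$, with \eqref{maxp} and \eqref{gain}, now give
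\[
 |A_\nu|\lesssim m\,e^{-\kappa(|\nu|-(1-\eps)L)},\qquad
 |D_\nu|\lesssim m\,e^{-\kappa(\nu+(1+\eps)L)},\qquad
 |B_\nu|\lesssim m\,e^{-\kappa L+2\kappa\nu}.
\]
Consequently, on every collar,
\[
 \sum_{|\nu|\ge L}|A_\nu|+\sum_{\nu\ge-L}|D_\nu|+\sum_{\nu\le0}|B_\nu|\lesssim m\,e^{-\kappa\eps L}.
\]
The identity $A=B+D$ gives the same bound for $\sum_{-L\le\nu\le0}|A_\nu|$ and for $\sum_{\nu<-L}|D_\nu|$. The symmetry of $A$ then gives it for $\sum_{0\le\nu\le L}|A_\nu|$. All coefficients of $A$ and $D$ are now covered, so
\[
 \sup_\Lambda\,(|A|+|D|)\lesssim m\,e^{-\kappa\eps L}.
\]
For small $t$ the left side is less than $m$. Hence $m=e^{-(1-2\eps)L}=t^{1/2-\eps}$.

\emph{Step 5: conclusion.} Estimate \eqref{maxp} now gives \eqref{decayodd}. It also gives $|B|\lesssim m\,e^{L\omega}=t^{\alpha/2-\eps}$ where $\alpha\ge\eps$, and hence \eqref{decayin}. Given $X$, choose $\kappa$ so small that the collars do not meet $X$, and take $\eps=\kappa/4$. By \eqref{gain}, $|B|\lesssim t^{1/2+\kappa/4}$ on $\{\omega=-2\kappa\}$. The maximum principle in each hole proves \eqref{decayout}. In the unbounded hole we apply it in the coordinate $1/(z-a)$, with $a\in\Omega_i$.
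\end{proof}

\subsection{Proof of Lemma~\ref{weight}}\label{proof:weight}
\begin{proof}
The norm $\|\Pi_tF\|$ is the supremum of $|\int f\overline v|$ over unit vectors $v\in\operatorname{Ran}\Pi_t$. For $f$ supported in $X$, apply Poincar\'e's inequality and \eqref{decayout} on a smooth bounded domain containing $X$ and relatively compact in the hole. For a dipole, $|\int f\overline v|=|\mathbf e\cdot\nabla v(z_0)|$. With $\alpha_0=\alpha(z_0)$, estimate \eqref{decayin} thus gives
\begin{equation}\label{upper}
 \|\Pi_\lambda F\|\lesssim\lambda^{\alpha_0/2-\eps}\qquad(0<\lambda\le2).
\end{equation}

For the lower bound, pick a point $z_j$, $j\ge1$, in each bounded component of $\C\setminus\overline\CC$. For small $t$, choose $c_j\in[0,1)$ such that the harmonic conjugate of $\frac\alpha2\log t+\sum_jc_j\log|z-z_j|$ has all its periods in $2\pi\mathbb Z$. Exponentiation gives a function $\Theta$, holomorphic near $\overline\CC$, with
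\[
 |\Theta|\asymp t^{\alpha/2}\qquad\text{and}\qquad|\Theta'|\lesssim t^{\alpha/2}\log(1/t)\qquad\text{on }\CC .
\]
Take $\eps<1-\alpha_0$, and a smooth cut-off $\chi$ equal to one where $\alpha\le1-\eps$ and to zero near $\Lambda$. Put $\varphi=(z-z_0)\chi\Theta$ on $\overline\CC$ and $\varphi=0$ on the rest of $\overline\MM$. Then
\[
 \|\widetilde\varphi\|\lesssim\log(1/t),\qquad|(F,\widetilde\varphi)|=|\Theta(z_0)|\asymp t^{\alpha_0/2},\qquad|\Delta\varphi|\lesssim t^{1/2-\eps}.
\]
For a unit vector $v\in\operatorname{Ran}\Pi_\lambda$, integration by parts in \eqref{even} gives
\[
 (Jv,\widetilde\varphi)=-\int_\CC(v\circ\sigma-v)\,\Delta\overline\varphi .
\]
By Poincar\'e's inequality and \eqref{decayodd}, the first factor is $O(\lambda^{1/2-\eps})$ in $L^2(\CC)$. For $\lambda>1/2$ the energy bound suffices. Hence $\|\Pi_\lambda J\widetilde\varphi\|\lesssim(t\lambda)^{1/2-\eps}$.

Fix $0<\theta<1$ and put $s=t^{1-\theta}$. Summing over $\lambda=2^js\le2$, $j\ge1$, and using \eqref{upper}, we find
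\[
 |((I-\Pi_s)F,\widetilde\varphi)|\le\sum_\lambda\frac2\lambda\,\|\Pi_\lambda F\|\,\|\Pi_\lambda J\widetilde\varphi\|
 \lesssim t^{1/2-\eps}s^{(\alpha_0-1)/2-2\eps}\le t^{\alpha_0/2+\theta(1-\alpha_0)/2-3\eps}.
\]
For $\eps<\theta(1-\alpha_0)/6$ this is $o(t^{\alpha_0/2})$. Therefore $|(\Pi_sF,\widetilde\varphi)|\gtrsim t^{\alpha_0/2}$, and
\[
 \|\Pi_sF\|\gtrsim\frac{s^{\alpha_0/(2-2\theta)}}{\log(1/s)}\qquad\text{for all small }s .
\]
Since $\theta$ is arbitrary, the lower bound follows. All constants are uniform in $\mathbf e$ and locally uniform in $z_0$.
\end{proof}

\section{Proofs of Section~\ref{sec:construction}}
\subsection{Proof of Lemma~\ref{corrugation}}\label{proof:corrugation}
\begin{proof}
\emph{Step 1: a perforated collar of the right modulus.} Let $\pi/n<d/6$ and $0<b<\pi/n$. Let $M$ be $Z(0,d)$ with the $n$ closed discs of radius $b$ centred at $2\pi j/n+id/2$ removed. The half-cell $M\cap\{0<\Re w<\pi/n\}$ is a quadrilateral with vertices $0$, $\pi/n$, $\pi/n+id$ and $id$. Map it conformally onto a rectangle $(0,\pi/n)\times(0,h_b)$, vertices to corresponding vertices. The height $h_b$ is continuous in $b$. It tends to $d$ as $b\to0$, and to $+\infty$ as $b\to\pi/n$, when the passage from bottom to top closes. Choose $b$ with $h_b=h$, and call the map $\psi$.

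By reflection in the vertical sides, $\psi$ extends to a conformal map of $M$ onto $Z(0,h)$ minus $n$ vertical slits. It commutes with the reflections in the lines $\Re w=j\pi/n$, and hence with translation by $2\pi/n$. Each component of $\partial M$ is a line or a circle, mapped continuously into a line. Thus $\psi$ is holomorphic near $\overline M$. On each small circle, it takes equal values at points symmetric about the vertical diameter. We extend $\psi$ to $M^-=\{\overline w:w\in M\}$ by $\psi(\overline w)=\overline{\psi(w)}$. It is then injective on $Z(-d/3,d/3)$.

\emph{Step 2: an abstract mirror shell.} Attach the closed collars $\overline{Z(0,d)}$ and $\overline{Z(-d,0)}$ to the top and bottom of $\overline{Z(-h,h)}$, using the conformal transition maps $\psi+ih$ and $\psi-ih$ on $Z(-d/3,d/3)$. The result is a bordered Riemann surface $X_n$, which is an annulus. We regard $Z(-h,h)$ as the shell and $M\sqcup M^-$ as $\MM$. Define
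\[
 \sigma=\overline\psi+ih\quad\text{on }M,\qquad\sigma=\overline\psi-ih\quad\text{on }M^- .
\]
This map is antiholomorphic near $\overline\MM$ and is the identity on the two seams. It sends $M$ and $M^-$ injectively into the upper and lower halves of the shell. It sends the small circles to the slits, and both components of $\partial X_n$ to $\{\Im w=0\}$.

On each small circle, let $\iota$ be the reflection in the vertical diameter. On $\partial X_n$, let it be $w\mapsto\overline w$. Then $\sigma\circ\iota=\sigma$. On each curve, $\iota$ is the restriction of an anticonformal symmetry of $\MM$ that preserves the boundary values of $\alpha$, and hence $\alpha$ itself. It therefore reverses orientation and preserves flux.

\emph{Step 3: straightening.} Let $\beta_n$ map $X_n$ conformally onto a straight cylinder in $\C/2\pi\mathbb Z$, with the upper end up and $\beta_n(0)=0$. We use the following fact. If $g$ is univalent on a fixed horizontal strip, $g(w+2\pi)=g(w)+2\pi$, and $g'$ has period $2\pi/n$, then
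\begin{equation}\label{koebe}
 g'=1+O(1/n)\qquad\text{locally uniformly}.
\end{equation}
Indeed, Koebe's distortion theorem \cite{pommerenke} bounds $g''/g'$ on smaller strips. So $g'$ varies by a factor $1+O(1/n)$ over a horizontal period, on which its mean is one.

Applied to the lift of $\psi$, \eqref{koebe} shows that $\psi(w)\to w$ locally uniformly on $Z(-d/3,d/3)$. Translation by $2\pi/n$ is a conformal automorphism of $X_n$, and $\beta_n$ conjugates it to a real translation. Hence \eqref{koebe} also applies to $\beta_n$ in the central chart $Z(-h,h)$. After reflection across $\partial X_n$, it applies in the collar charts $Z(-d/3,2d)$ and $Z(-2d,d/3)$ as well. These charts overlap the central one, and the transition maps tend to $w\pm ih$. It follows that $\beta_n\to w$ in the central chart and $\beta_n\to w\pm ih$ in the collar charts, locally uniformly and with all derivatives.

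For large $n$, the map $\Phi\circ\beta_n$ therefore embeds $X_n$ conformally in $\Phi(Z(-T,T))$, analytically up to the boundary. The image of $Z(-h,h)$ is a mirror shell. Its holes are the images of the $2n$ discs and the two complementary components of the image of $X_n$. Its interfaces are the images of $\{\Im w=0\}$ in the collar charts, so they converge in $C^\infty$ to $\Phi(\{\Im w=\pm h\})$. The discs of the upper collar shrink to the line $\Im w=d/2$, which gives the statement about $\CC$.
\end{proof}

\subsection{Proof of Lemma~\ref{collar}}\label{proof:collar}
\begin{proof}
Let $\Psi:Z(-h,h)\to\Omega_s$ be conformal, with the upper end corresponding to $\Gamma_e$. Take $d_0\in(0,h)$ small and put $T=h+d_0$. Then $\Psi$ extends injectively to a neighbourhood of $\overline{Z(-T,T)}$, and the Jordan domain $W$ bounded by $\Psi(\{\Im w=T\})$ satisfies $\overline W\subset N\setminus K$.

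Since $\C\setminus K$ is connected, $K$ is covered by finitely many smooth Jordan domains with disjoint closures in $N\setminus\overline W$. Join each of them to $W$ by a smooth arc in $N$. Choose the arcs disjoint, and meeting the closed domains only at their endpoints. Thickening them to width $\eta$ produces simply connected domains $W_\eta$ with $W\cup K\subset W_\eta\subset N$.

As $\eta\downarrow0$, these domains converge to the kernel $W$ with respect to any point of $W$. Carath\'eodory's kernel theorem \cite{pommerenke} states that the normalised Riemann maps then converge locally uniformly. Hence there are conformal bijections $\Xi_\eta:W\to W_\eta$ tending to the identity locally uniformly.

Fix $\eta$ small and put $\Phi=\Xi_\eta\circ\Psi$. Then $\Phi(Z(-h,h))$ is as close to $\Omega_s$ as we wish. Moreover, $\Xi_\eta^{-1}(K)$ is a compact subset of $W$ that avoids the closed Jordan domain bounded by $\Psi(\{\Im w=h+d_0/2\})$. It therefore lies in $\Psi(Z(h+d_0/2,h+d))$ for some $d\in(d_0/2,d_0)$, and this $d$ has the required property.
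\end{proof}

\section{Proofs of Section~\ref{sec:fold}}
\subsection{Proof of Lemma~\ref{farfield}}\label{proof:farfield}
\begin{proof}
The fold is univalent near infinity and bounded on bounded sets. We can thus choose $R$ so that $U=\{|z|>R/2\}$ lies in the exterior and each value in $\FF(U)$ is taken exactly once in $\C$. For a source $g$ supported in $U$, with free potential $F_g$, put
\[
 v_g(z)=\frac1{2\pi}\int\log|\FF(z)-\FF(\cdot)|\,g .
\]
Then $v_g\in\HH$ and $\Delta v_g=g$ in $U$. Off the support of $g$, \eqref{foldsolves} applies. Hence $\nabla\cdot(a_0\nabla v_g)=g$ in $\C$, that is, $F_g=-Jv_g$.

On a sectorial path, $J(\zeta-J)^{-1}$ is uniformly bounded. By \eqref{norm}, the source $g$ therefore has $E\lesssim\ell$. An element of $\ker J$ is orthogonal to every $F_g$, so it is constant in $U$. Lemma~\ref{spectrum} gives $\ker J=\{0\}$.

By dominated convergence in the spectral theorem, $Ju_\ell\to-F$ for every source $f$. Consequently,
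\[
 \int u_\ell\,g=-(u_\ell,F_g)=(Ju_\ell,v_g)\to-(F,v_g)=\int fv_g=\int u_0\,g,
\]
where $u_0$ is the claimed limit. The functions $u_\ell-u_0$ are harmonic in $U$ and vanish at infinity, and their gradients tend to zero as distributions. They therefore tend to zero uniformly on $\{|z|\ge R\}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lemniscate}}\label{proof:lemniscate}
\begin{proof}
Let $\phi$ map each component of $\widehat\C\setminus\overline D$ conformally onto $\{|w|>1\}\cup\{\infty\}$, with $\phi(\infty)=\infty$, and continue it across $\partial D$. Fix $\theta<1$ so close to one that $V=\{|\phi|>\theta^2\}$ is a union of analytic Jordan domains whose closures are disjoint and contain no pole of $H$. Let $Q$ be the denominator of $H$ in lowest terms, and define
\[
 R_n(z)=\phi(z)^n\mathbf 1_V(z)+\frac{Q(z)}{2\pi i}\int_{\partial(\C\setminus V)}\frac{\phi(\xi)^n}{Q(\xi)}\,\frac{d\xi}{\xi-z}.
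\]
The jumps across $\partial V$ cancel. Thus $R_n$ is rational, and both $R_n$ and $HR_n$ are holomorphic in $D$. On $\{|\phi|\ge\theta\}$, the integral is $O(\theta^{2n})$ and $|Q|\lesssim|\phi|^{\deg Q}$. For $n\ge\deg Q$ this gives
\[
 R_n=\phi^n\,(1+O(\theta^n))\qquad\text{on }\{|\phi|\ge\theta\}.
\]
By the maximum principle, $R_n=O(\theta^n)$ on the complement of this set.

Choose $\beta>1$ with $\beta^2<\min_X|\phi|$, and put $M_n=\beta^{2n}$ and $H_n=H+M_n/R_n$. Then $H_n(\infty)=H(\infty)$ and $H_n\to H$ on $X$. On $\{|\phi|\ge\beta\}$ we have $H_n/M_n\to0$ uniformly. On the complement of that set, the maximum principle gives $HR_n/M_n=O(\beta^{-n})$, so
\[
 H_n/M_n=(1+O(\beta^{-n}))/R_n .
\]
For large $n$, the set $\{|H_n|>M_n\}$ therefore contains the complement of $\{|\phi|>\theta\}$ and avoids $\{|\phi|\ge\beta\}$. In between, the harmonic functions $n^{-1}\log|H_n/M_n|$ converge uniformly to $-\log|\phi|$, whose gradient does not vanish. Their zero sets are thus regular and converge to $\partial D$ in $C^\infty$.
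\end{proof}

\subsection{Proof of Lemma~\ref{trial}}\label{proof:trial}
\begin{proof}
Choose $k$ with $b^k\asymp|\zeta|\asymp\ell$. The inequality
\[
 |(F,v_k)|\le\|(\zeta-J)^{-1}F\|\,\big(|\zeta|\,\|v_k\|+\|Jv_k\|\big)
\]
gives $\|(\zeta-J)^{-1}F\|\gtrsim\ell^{\beta-1}$. Now apply \eqref{norm}.
\end{proof}

\section{Proofs of Section~\ref{sec:generic}}
\subsection{Proof of Lemma~\ref{resonant}}\label{proof:resonant}
\begin{proof}
We may assume that the shell is analytic. Apply Lemma~\ref{lemniscate} with $D=\Omega_s$, $H=1/(z-a)$ and $X=\widehat\C\setminus N$. Fix $n$ so large that $|\int fH_n^k-b|\le2|b|/3$ for all $f\in\mathscr S$. Put $G=e^{i\theta}H_n/M_n$, where $\arg(e^{ik\theta}b)=\pi/4$. Since $2/3<1/\sqrt2$, the real and imaginary parts of $\int fG^k$ have a positive lower bound on $\mathscr S$.

For small $q\ge0$, let $\Omega^q$ be the preimage under $1/G$ of the interior of the ellipse $\{w+q/w:|w|=1\}$. These are shells, and they converge to $\Omega^0=\{|G|>1\}$ as $q\to0$.

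Outside the ellipse use the coordinate $w$, $|w|>1$. The function $h_k=w^k+q^kw^{-k}$ is a polynomial in $w+q/w$. Define continuous functions by
\[
 e_-=\begin{cases}\Re w^{-k}&\text{outside the ellipse},\\ \Re h_k/(1+q^k)&\text{inside},\end{cases}\qquad
 e_+=\begin{cases}\Im w^{-k}&\text{outside the ellipse},\\ -\Im h_k/(1-q^k)&\text{inside}.\end{cases}
\]
Differentiation in $|w|$ gives $(1-\lambda)\partial_\nu e_\pm|_{\rm in}+(1+\lambda)\partial_\nu e_\pm|_{\rm out}=0$ with $\lambda=\pm q^k$. This relation is conformally invariant, so $e_\pm\circ(1/G)$ are eigenvectors of $J_q$ with eigenvalues $\pm q^k$. Their norms stay bounded as $q\to0$. Outside $N$, they converge uniformly to $\Im G^k$ and $\Re G^k$, respectively. The spectral measure $\mu_q$ of $F$ for $J_q$ therefore satisfies $\mu_q(\{\pm q^k\})\ge c_1>0$, for both signs, all small $q$ and all $f\in\mathscr S$.

Let $|\zeta|=q^k$ and $v=y(\zeta-J_q)^{-1}F$, so that $\|v\|\le\|F\|$. One of the points $\pm q^k$ is within $2y$ of $\zeta$. Hence
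\begin{equation}\label{pairing}
 -\Im(v,F)=\int\frac{y^2}{|\zeta-\lambda|^2}\,d\mu_q(\lambda)\ge\frac{c_1}4 .
\end{equation}
Suppose that the lemma fails for a disc $B$. Then $\|\nabla v\|_{L^2(B)}\to0$ along a sequence of triples $(q,\zeta,f)$ with $q\to0$. Passing to a subsequence, $F\to F_*$ strongly and $v\rightharpoonup v_*$ weakly. We have $J_qv=\zeta v-yF\to0$, and $J_q\to J_0$ strongly, so $J_0v_*=0$. Since $v_*$ is constant on $B$, Lemma~\ref{spectrum} gives $v_*=0$. Then $(v,F)\to0$, which contradicts \eqref{pairing}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{alex} K.~Alexopoulos. Phase transitions and sharp localisation in anomalous localised resonance. arXiv:2611.13936, 2026.
\bibitem{ammari} H.~Ammari, G.~Ciraolo, H.~Kang, H.~Lee and G.~W. Milton. Spectral theory of a Neumann--Poincar\'e-type operator and analysis of cloaking due to anomalous localized resonance. \emph{Arch. Ration. Mech. Anal.}, 208:667--692, 2013.
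\bibitem{chung} D.~Chung, H.~Kang, K.~Kim and H.~Lee. Cloaking due to anomalous localized resonance in plasmonic structures of confocal ellipses. \emph{SIAM J. Appl. Math.}, 74:1691--1707, 2014.
\bibitem{eks} P.~Ebenfelt, D.~Khavinson and H.~S. Shapiro. An inverse problem for the double layer potential. \emph{Comput. Methods Funct. Theory}, 1:387--401, 2001.
\bibitem{hormander} L.~H\"ormander. \emph{The Analysis of Linear Partial Differential Operators I}. Springer, second edition, 1990.
\bibitem{kanglee} H.~Kang and H.~Lee. Coated inclusions of finite conductivity neutral to multiple fields in two-dimensional conductivity or anti-plane elasticity. \emph{European J. Appl. Math.}, 25:329--338, 2014.
\bibitem{kps} D.~Khavinson, M.~Putinar and H.~S. Shapiro. Poincar\'e's variational problem in potential theory. \emph{Arch. Ration. Mech. Anal.}, 185:143--184, 2007.
\bibitem{kohn} R.~V. Kohn, J.~Lu, B.~Schweizer and M.~I. Weinstein. A variational perspective on cloaking by anomalous localized resonance. \emph{Comm. Math. Phys.}, 328:1--27, 2014.
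\bibitem{lpy} K.~Lazebnik, P.-O. Paris\'e and M.~Younsi. Rational lemniscates and the matching problem. arXiv:2507.03547, 2025.
\bibitem{leonhardt} U.~Leonhardt and T.~G. Philbin. General relativity in electrical engineering. \emph{New J. Phys.}, 8:247, 2006.
\bibitem{review} R.~C. McPhedran and G.~W. Milton. A review of anomalous resonance, its associated cloaking, and superlensing. \emph{C. R. Phys.}, 21:409--423, 2020.
\bibitem{milton} G.~W. Milton and N.-A.~P. Nicorovici. On the cloaking effects associated with anomalous localized resonance. \emph{Proc. R. Soc. A}, 462:3027--3059, 2006.
\bibitem{folded} G.~W. Milton, N.-A.~P. Nicorovici, R.~C. McPhedran, K.~Cherednichenko and Z.~Jacob. Solutions in folded geometries, and associated cloaking due to anomalous resonance. \emph{New J. Phys.}, 10:115021, 2008.
\bibitem{nguyen} H.-M. Nguyen. Cloaking via anomalous localized resonance for doubly complementary media in the quasistatic regime. \emph{J. Eur. Math. Soc.}, 17:1327--1365, 2015.
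\bibitem{nmm} N.~A. Nicorovici, R.~C. McPhedran and G.~W. Milton. Optical and dielectric properties of partially resonant composites. \emph{Phys. Rev. B}, 49:8479--8482, 1994.
\bibitem{pendry} J.~B. Pendry and S.~A. Ramakrishna. Focusing light using negative refraction. \emph{J. Phys.: Condens. Matter}, 15:6345--6364, 2003.
\bibitem{pommerenke} Ch.~Pommerenke. \emph{Boundary Behaviour of Conformal Maps}. Springer, 1992.
\bibitem{stahl} H.~Stahl. Orthogonal polynomials with complex-valued weight function, I and II. \emph{Constr. Approx.}, 2:225--251, 1986.
\bibitem{walsh} J.~L. Walsh. \emph{Interpolation and Approximation by Rational Functions in the Complex Domain}. American Mathematical Society, 1935.
\bibitem{yulim} S.~Yu and M.~Lim. Shielding at a distance due to anomalous resonance. \emph{New J. Phys.}, 19:033018, 2017.
\end{thebibliography}
\end{document}
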